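\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lk}{\mathfrak{k}}
\newcommand{\lp}{\mathfrak{p}}
\newcommand{\lt}{\mathfrak{t}}
\newcommand{\la}{\mathfrak{a}}
\newcommand{\ld}{\mathfrak{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\trop}{\mathrm{t}}

\theoremstyle{plain}
\newtheorem*{plainthm}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
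\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{eg}[lem]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\begin{document}

\title{Stokes multipliers, periods and string polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In 1983 Guillemin and Sternberg \cite{GS} showed that the eigenvalues of the corners of a Hermitian matrix are the action variables of an integrable system, and that their values fill the Gelfand--Zeitlin cone. Every compact group $K$ has analogues of this cone, the string cones of the theory of canonical bases. Every $K$ also has an explicit polynomial integrable system, that of Mishchenko and Fomenko \cite{MF}. The aim of this paper is to show that the two fit together, and that the link between them is the Stokes phenomenon.

Our starting point is the work of Boalch \cite{Bo01,Bo02}. Let $G$ be the complexification of $K$, which we take to be simple and simply connected, and let $\lp=\ii\lk$ be the space of Hermitian elements of $\g$. Fix a regular element $u\in\lp$. For $X\in\lp$ the equation
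\begin{equation}\label{eqn: ode}
\frac{dF}{dx}=\ii\Bigl(u-\frac{X}{\pi x}\Bigr)F
\end{equation}
has a $G$-valued Stokes multiplier $b(u,X)$, lying in the Poisson Lie group $K^*$ dual to $K$. Boalch proved that $X\mapsto b(u,X)$ is a Poisson diffeomorphism $\lk^*\cong K^*$, of the kind whose existence is due to Ginzburg and Weinstein \cite{GW}. Now $K^*$ carries the generalised minors $\Delta_\ga$, indexed by the extremal weights $\ga$ of the fundamental representations, and the string cones describe their typical rates of growth \cite{ABHL}. So one would like to know how $b(u,sX)$ grows as $s\to\infty$.

After rescaling $x$ this is the WKB problem for \eqref{eqn: ode}. The expected answer involves the cameral curve $\Sigma$, the set of pairs $(x,w)\in\IC\times\lt$ such that $w$ has the same invariants as $X-xu$, and its periods
\begin{equation}\label{eqn: period}
Z_c=\frac{1}{2\pi\ii}\oint_c w\,\frac{dx}{x}\ \in\ \lt .
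\end{equation}
The coefficients of the equations of $\Sigma$ are the Mishchenko--Fomenko Hamiltonians, which we collect into a map $\Pi_u$. A reduced word $\bi$ for the longest element of the Weyl group singles out a set $\Ga_\bi$ of $(\dim K+\operatorname{rank}K)/2$ extremal weights, and a polyhedral cone $\cC_\bi\subset\IR^{\Ga_\bi}$ whose slices are the string polytopes. We will prove:

\begin{plainthm}
For every such $K$ and every regular $u$ there are an open set $\Omega\subset\lp$ of full measure, which is a union of fibres of $\Pi_u$, and real analytic functions $M_\ga$ on $\Omega$, with the following properties.

$1)$ As $s\to\infty$, locally uniformly in $X\in\Omega$,
$$\log\bigl\vert\Delta_\ga\bigl(b(u,sX)\bigr)\bigr\vert=sM_\ga(X)+O(1).$$

$2)$ Each $M_\ga$ is locally a finite sum of terms $\om(\Real Z_c)$, where $\om$ is a weight and $c$ is a loop on $\Sigma$.

$3)$ The functions $M_\ga$, $\ga\in\Ga_\bi$, are action variables for the Mishchenko--Fomenko system. They generate a torus action on $\Omega$ whose orbits are the fibres of $\Pi_u$, and they identify $\Pi_u(\Omega)$ with an open subset of full measure of $\cC_\bi$.
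\end{plainthm}

Thus the Stokes map has a tropical limit, and this limit is a Gelfand--Zeitlin system for $K$. The growth of any matrix entry of $b$, in any representation, can be read off from it. We do not prove that the $M_\ga$ extend continuously to all of $\lp$, and we make no statement about the arguments of the minors.

The history of the question is as follows. For $U(n)$, Alekseev, Lane and Li \cite{ALL} obtained the Gelfand--Zeitlin system as the tropical limit of the Ginzburg--Weinstein map of \cite{AM}, a map which is itself built from that system. Xu \cite{Xu} computed Boalch's map in terms of Gamma functions in a degenerate limit of $u$, the `caterpillar' limit. Alekseev, Neitzke, Xu and Zhou \cite{ANXZ} deduced that the exponents of the minors are periods in that limit. For nearby non-degenerate $u$ they obtained predictions from spectral networks \cite{GMN} when $n=2,3$, and conjectured the same picture for larger $n$. Parts 1) and 2) establish the existence of these exponents, and their expression as periods, for all $n$ and all $u$. For general $K$ the limit of the Poisson structure of $K^*$ was found in \cite{ABHL}, and was used in \cite{AHLL} to construct large action-angle charts without passing to a limit of Ginzburg--Weinstein maps. Integrable systems whose images are string polytopes have been built by toric degeneration \cite{HK,HL}, but their Hamiltonians are defined by a limiting gradient flow and are not explicit.

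The proof uses isomonodromy in place of exact WKB analysis. For large $s$ the isomonodromy flow preserves the real parts of the periods up to $O(1/s)$. This principle goes back to Boutroux and underlies Whitham averaging (cf. \cite{Tak,Kri}); here it follows from an exact identity. It allows us to move $u$ to a wall of the Weyl chamber, where an $SU(2)$ symmetry appears. The idea of finding crystal operators on the walls is taken from the work of Halacheva, Kamnitzer, Rybnikov and Weekes \cite{HKRW} on Bethe vectors. On the Stokes side the $SU(2)$ symmetry builds each Demazure module from a smaller one, and this determines the exponents recursively.

Section \ref{sn: curves} states the facts needed about cameral curves and isomonodromy, with most proofs postponed to Appendix \ref{apx: pfs}. Section \ref{sn: limit} proves parts 1) and 2) of the theorem and Section \ref{sn: actions} proves part 3). Appendix \ref{apx: cone} matches our definition of $\cC_\bi$ with the usual one and spells out the case of $SU(n)$.

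\section{Cameral Curves and Isomonodromy}\label{sn: curves}

Fix a maximal torus $T\subset G$ complexifying one of $K$, and put $\la=\lt\cap\lp$. Let $\delta:\g\to\lt$ be the projection along the root spaces and $\Real:\lt\to\la$ the projection along $\ii\la$. Choose simple roots $\al_1,\ldots,\al_r$, with fundamental weights $\om_j$, $\rho=\sum\om_j$, open Weyl chamber $\la_+$ and Weyl group $W$. Let $U$ be the unipotent group of the $N$ positive roots, and let $B=TU$. We assume $r\ge2$. (For $SU(2)$ the theorem is immediate, since $b$ is determined up to a phase by its diagonal and its singular values.) The invariant form on $\g$ is normalised so that short roots have squared length $2$. It lets us view weights as elements of $\la$, on which the roots take integer values. For $X\in\lp$ write $\mu=\delta(X)$, and let $\lambda$ be the dominant conjugate of $X$.

For $u\in\la_+$ equation \eqref{eqn: ode} has $K$-valued solutions $F_\pm$ on the two halves of the real axis, asymptotic to $e^{\ii ux}\vert x\vert^{-\ii\mu/\pi}$ as $x\to\pm\infty$. Continue $F_+$ through the upper half-plane and define $b(u,X)$ by $F_+=F_-b$. This is the element $b_-$ of \cite{Bo02} for $z=1/x$, $A_0=-\ii u$ and residue $\ii X/\pi$. We need the following results from Section 4 and Appendix B of that paper.

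\begin{thm}[Boalch]\label{thm: boalch}
One has $b(u,X)\in e^\mu U\cap Ke^XK$. The map $X\mapsto b(u,X)$ is a diffeomorphism from $\lp$ to $K^*=\exp(\la)U$, and is Poisson up to a constant factor. If $u$ moves with velocity $v$ then $b(u,sX)$ is constant along the solutions of
\begin{equation}\label{eqn: imd}
\frac{dX}{d\tau}=\frac{s}{\pi}V_v(X),\qquad V_v(X):=\ii[X,Y],\qquad Y:=\ad_u^{-1}[v,X].
\end{equation}
\end{thm}

The field $V_v$ is Hamiltonian. It preserves $\lambda$, $\mu$ and Lebesgue measure, and it has the Lax form
\begin{equation}\label{eqn: lax}
V_v(X)=\ii[X-xu,\,Y-xv].
\end{equation}

Let $P_1,\ldots,P_r$ be homogeneous generators of the invariant polynomials, real on $\lp$, of degrees $d_j$. The top two coefficients of $P_j(X-xu)$, as a polynomial in $x$, depend only on $u$ and $\mu$. There remain $\sum(d_j-1)=N$ coefficients. Together with $\mu$ they form the {\em Mishchenko--Fomenko map}
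$$\Pi_u:\lp\longrightarrow Q:=\la\times\IR^N .$$
Its components Poisson commute \cite{MF} and are annihilated by $V_v$, and the map $(u,X)\mapsto(u,\Pi_u(X))$ is proper.

A pair $(u,q)\in\la\times Q$ determines a polynomial map $\IC\to\lt/W$, and the {\em cameral curve} $\Sigma$ is the pullback of $\lt\to\lt/W$. Let $\ld$ be the invariant polynomial equal to $\prod_{\al>0}\al^2$ on $\lt$. It pulls back to a polynomial $\ld_{u,q}(x)$ of degree at most $2N$, whose zeros are the branch points of $\Sigma$. Put
$$D(u,q):=\Disc_{2N}(\ld_{u,q})/\ld(u).$$
By the $i$th {\em wall} we mean the set where $\al_i=0$ and the other simple roots are positive. Let $\la'_+$ be the union of $\la_+$ and its walls, and define
$$\cB:=\bigl\{(u,\Pi_u(X))\ \big\vert\ u\in\la_+',\ X\in\lp,\ D(u,\Pi_u(X))\ne0\bigr\},$$
with fibres $\cB_u\subset Q$.

If $u$ is in the closed chamber and has centraliser $L$, put $K_L=K\cap L$, let $X_L$ be the projection of $X$ to $\operatorname{Lie}(L)$ and let $\lambda_L\in\la$ be its $L$-dominant $K_L$-conjugate. If $X_L$ is regular in $\operatorname{Lie}(L)$ then near $x=\infty$ the curve $\Sigma$ consists of the $W$-conjugates of a sheet
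\begin{equation}\label{eqn: sheet}
w=-xu+\lambda_L+O(1/x).
\end{equation}

\begin{lem}\label{lem: base}
$1)$ $D$ is a polynomial and $\cB$ is open in $\la'_+\times Q$. On $\cB$ the zeros of $\ld_{u,q}$ are simple and non-real. If $u\in\la_+$ then $\Pi_u$ is a submersion above $\cB_u$.

$2)$ For each $u\in\la'_+$ almost every $X$ lies above $\cB_u$, and a Borel subset of $\cB_u$ is null if and only if its preimage is.

$3)$ If $u$ is on the $i$th wall and $q=\Pi_u(X)\in\cB_u$ then $\lambda_L=\mu+\ep_i\al_i^\vee$, where $\ep_i$ and $\varphi_i:=\ep_i+\al_i(\mu)$ are positive analytic functions of $q$. The $K_L$-orbit of $X$ maps onto the segment $q+t\al_i^\vee$, $-\varphi_i\le t\le\ep_i$, and the interior of this segment lies in $\cB_u$.
\end{lem}

Here $t\al_i^\vee$ is added to the component $\mu$ of $q$. We will call the open segment the {\em string} through $q$.

A loop $c$ on $\Sigma$ will always avoid the branch points and $x=0$. It deforms to nearby curves, so \eqref{eqn: period} defines a germ of an analytic function of $(u,q)$.

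\begin{defn}
A {\em real period} at a point of $\cB$ over $\la_+$ is a finite sum of germs $\om(\Real Z_c)$, with $\om$ a weight. A real period at a point over a wall is an analytic germ which is a real period at the nearby points over $\la_+$.
\end{defn}

For example $\om(\lambda)$ and $\om(\mu)$ are real periods, coming from circles around $0$ and $\infty$. Over the $i$th wall
\begin{equation}\label{eqn: eps}
\ep_i=\om_i(Z_c)-\om_i(\mu),
\end{equation}
where $c$ is a large circle on the sheet \eqref{eqn: sheet}. This $Z_c$ stays real nearby, because complex conjugation preserves the sheet. Thus \eqref{eqn: eps} extends $\ep_i$ to a real period.

Given a loop $c$, write $X-xu=\Ad_g(w)$ along it, with $g$ a smooth closed loop in $G$. This is possible as $T$ is connected. Put $\be_c:=\oint_c\delta(g^{-1}dg)$. Another choice of $g$ changes $\be_c$ by $2\pi\ii$ times a cocharacter, so $\Real\be_c$ is a smooth function of $(u,X)$, defined on a neighbourhood of the whole fibre of $\Pi_u$. Let $\partial_v$ denote the derivative in $u$ at fixed $X$. The basic identity is:

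\begin{lem}\label{lem: identity}
For $u\in\la_+$ one has $2\pi\,\partial_v\Real Z_c=V_v(\Real\be_c)$. Hence along any solution of \eqref{eqn: imd}
\begin{equation}\label{eqn: voros}
\frac{d}{d\tau}\Real\Bigl(Z_c-\frac{\be_c}{2s}\Bigr)=-\frac{1}{2s}\,\partial_v\Real\be_c .
\end{equation}
\end{lem}
\begin{proof}
Let $J=\oint_c\delta(\Ad_g^{-1}v)\,dx$. First order perturbation theory gives $\partial_vw=-x\,\delta(\Ad_g^{-1}v)$, so $2\pi\,\partial_vZ_c=\ii J$. By \eqref{eqn: lax}, along $V_v$ we may take $\dot g=-\ii(Y-xv)g$. Then $g^{-1}dg$ has derivative $\ii\Ad_g^{-1}(v)\,dx$, so $V_v(\be_c)=\ii J$ too. Equation \eqref{eqn: voros} follows, since $V_v(Z_c)=0$.
\end{proof}

\begin{lem}\label{lem: foliation}
At each point of $\cB$ there are $r+N$ functions, of the form $\om(\mu)$ or $\om(\Real Z_c)$ with $c$ a loop on the corresponding curve, which together with $u$ are local coordinates. Their level sets define an analytic foliation of $\cB$, and all real periods are constant on its leaves. A real period may be continued, as a real period, along any path in $\cB$.
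\end{lem}

A {\em lift} of a path $u(\tau)$ will mean a path $(u(\tau),q(\tau))$ in a leaf.

\begin{prop}\label{prop: adiabatic}
Let $u(\tau)$, $0\le\tau\le1$, be a line segment in $\la'_+$ which lies in $\la_+$ for $\tau<1$, and suppose it has a lift $q(\tau)$. There is a constant $C$ with the following property, for all large $s$ and all lifts $q'$ close enough to $q$. If a solution of \eqref{eqn: imd} has $\Pi_{u(\tau)}(X(\tau))=q'(\tau)$ at one time $\tau<1$, then
$$\bigl\vert\Pi_{u(\tau)}(X(\tau))-q'(\tau)\bigr\vert\le C/s\qquad\text{for all }\tau<1.$$
\end{prop}
\begin{proof}
Cover the lift by finitely many relatively compact charts from Lemma \ref{lem: foliation}. By properness $\Real\be_c$ and its derivatives are bounded above each chart, up to and including the wall. So by \eqref{eqn: voros} the $r+N$ coordinates change by $O(1/s)$ while the solution remains above that chart. For large $s$ it therefore follows $q'$ from each chart to the next.
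\end{proof}

\begin{lem}\label{lem: transport}
For each $u\in\la_+$ and each $i$ there is a point $u_i$ of the $i$th wall such that lifting the segment from $u$ to $u_i$ defines a diffeomorphism $W_i$ between open subsets of full measure of $\cB_u$ and of $\cB_{u_i}$.
\end{lem}

Finally we need to know what happens to $b$ at the boundary of the chamber. Identify $K^*$ with the symmetric space $K\backslash G$, on which $G$ acts isometrically on the right.

\begin{lem}\label{lem: coalesce}
Let $u_0$ be in the closed chamber, with centraliser $L$, and let $R>0$. If $u\in\la_+$ is close enough to $u_0$ then, for all $\vert X\vert\le R$, the subsets
$$\{b(u,\Ad_kX)\ \vert\ k\in K_L\}\qquad\text{and}\qquad b(u,X)\cdot K_L$$
of $K\backslash G$ are at Hausdorff distance at most $1$.
\end{lem}

The neighbourhood of $u_0$ depends on $R$. This will do no harm, because Proposition \ref{prop: adiabatic} is uniform up to the wall.

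\section{The Tropical Limit}\label{sn: limit}

Fix $u\in\la_+$ and write $\Pi=\Pi_u$ and $b_s(X)=b(u,sX)$.

\medskip
{\bf Minors and the cone.}
Let $E_j$ be the fundamental representations, with $K$-invariant Hermitian products, and let $\Ga=\bigcup_jW\om_j$. For $\ga\in W\om_j$ choose a unit vector $v_\ga\in E_j$ of weight $\ga$, and let $E_\ga$ be the Demazure module, the $B$-submodule that it generates. Define
$$\Delta_\ga(g):=\langle gv_\ga,v_{\om_j}\rangle,\qquad
f_\ga(g):=\log\bigl\Vert g\vert_{E_\ga}\bigr\Vert .$$
The $f_\ga$ are Lipschitz functions on $K\backslash G$. At $b(u,X)$ we have $f_{\om_j}=\om_j(\mu)$ and $f_{w_0\om_j}=\om_j(\lambda)$, where $w_0\in W$ is the longest element.

Fix a reduced word $\bi=(i_1,\ldots,i_N)$ for $w_0$. Put $w_k=s_{i_1}\cdots s_{i_k}$ and $\ga_k=w_k\om_{i_k}$ for $1\le k\le N$, and let $\Ga_\bi=\{\om_1,\ldots,\om_r,\ga_1,\ldots,\ga_N\}$. This set contains all the $w_0\om_j$. Write
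$$y(b):=\bigl(\log\vert\Delta_\kappa(b)\vert\bigr)_{\kappa\in\Ga_\bi},\qquad \theta_k:=\arg\Delta_{\ga_k}(b).$$
The next lemma assembles known facts, and is proved in Appendix \ref{apx: pfs}.

\begin{lem}\label{lem: density}
The $\Delta_\kappa$, $\kappa\in\Ga_\bi$, identify the subset of $B$ where none of them vanishes with $(\IC^*)^{\Ga_\bi}$. Up to constant factors, the image of Lebesgue measure under $X\mapsto b(u,X)=e^\mu n$ is
\begin{equation}\label{eqn: density}
\prod_{\al>0}\frac{\al(\lambda)}{\sinh\al(\lambda)}\;e^{2\rho(\mu)}d\mu\,dn
=\prod_{\al>0}\frac{\al(\lambda)}{1-e^{-2\al(\lambda)}}\;
\prod_j\frac{\vert\Delta_{w_0\om_j}(b)\vert^2}{\Vert b\vert_{E_j}\Vert^2}\;dy\,d\theta .
\end{equation}
\end{lem}

Thus every regular function $\phi\neq0$ on $B$ is a Laurent polynomial in the $\Delta_\kappa$. Let $\phi^\trop(y)$ be the maximum of the integral linear forms given by the exponents of its monomials. Call $y$ {\em generic} if its coordinates are linearly independent over $\IQ$. Near a generic $y$ a single monomial dominates, so that
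\begin{equation}\label{eqn: dominant}
\log\vert\phi(b)\vert=\phi^\trop(y(b))+O(1)\quad\text{if $s$ is large and $y(b)/s$ is near $y$.}
\end{equation}

\begin{defn}\label{def: cone}
The cone $\cC_\bi\subset\IR^{\Ga_\bi}$ is defined by the inequalities $\phi^\trop(y)\le y_{w_0\om_j}$, for all $j$ and all nonzero matrix coefficients $\phi$ of $B$ acting on $E_j$.
\end{defn}

This is a rational convex polyhedral cone. Define $\lambda(y)\in\la$ by $\om_j(\lambda(y))=y_{w_0\om_j}$. The slices of $\cC_\bi$ with fixed $\lambda(y)$ are the string polytopes (Appendix \ref{apx: cone}).

\medskip
{\bf Crystal operators.}
Use the maps $W_i$ of Lemma \ref{lem: transport} to carry the functions $\ep_i$ and the strings from the walls to $\cB_u$. Thus $\ep_i(q)$ means $\ep_i(W_i(q))$, and
$$e_i^t(q):=W_i^{-1}\bigl(W_i(q)+t\al_i^\vee\bigr).$$
This is analytic on an open set of pairs $(q,t)$, and $\ep_i(e^t_iq)=\ep_i(q)-t$. Fubini's theorem gives:
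\begin{enumerate}
\item[$(*)$] If $S\subset\cB_u$ has full measure then, for almost every $q$, the point $e_i^tq$ is defined and lies in $S$ for almost every $t\in(0,\ep_i(q))$.
\end{enumerate}
Let $L$ now be the centraliser of $u_i$.

\begin{prop}\label{prop: move}
Let $q=\Pi(X)$. The following hold as $s\to\infty$, uniformly for $(q,t)$ in a compact subset of the domain of $e^t_i(q)$.

$1)$ $f_{s_i\om_i}(b_s(X))=s\bigl(\om_i(\mu)+\ep_i(q)\bigr)+O(1)$.

$2)$ If $k\in K_L$ and $f_{\om_i}(b_s(X)k)=s(\om_i(\mu)+t)+O(1)$, then there is an $X'$ such that $\Pi(X')=e_i^tq+O(1/s)$ and $b_s(X')$ is within distance $1$ of $b_s(X)k$.
\end{prop}
\begin{proof}
Solve \eqref{eqn: imd} along the segment from $u$ to $u_i$, starting at $X$. Stop at a point $(u',X_1)$ with $u'$ within $1/s$ of $u_i$, and so near to $u_i$ that Lemma \ref{lem: coalesce} applies to $sX_1$. Then $b(u',sX_1)=b_s(X)$, and $\Pi_{u_i}(X_1)=W_i(q)+O(1/s)$ by Proposition \ref{prop: adiabatic}.

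The group $K_L$ is transitive on the unit sphere of $E_{s_i\om_i}\cong\IC^2$, so $f_{s_i\om_i}(g)=\max_kf_{\om_i}(gk)$. By Lemma \ref{lem: coalesce}, for $g=b_s(X)$ this equals $s\max_k\om_i(\delta(\Ad_kX_1))+O(1)$. Part 3) of Lemma \ref{lem: base} now gives 1).

For 2), Lemma \ref{lem: coalesce} provides a $K_L$-conjugate $X_1'$ of $X_1$ with $b(u',sX_1')$ within distance $1$ of $b_s(X)k$. Applying $f_{\om_i}$ shows that $\delta(X_1')=\mu+t\al_i^\vee+O(1/s)$. Therefore $\Pi_{u_i}(X_1')=W_i(e_i^tq)+O(1/s)$. Solve \eqref{eqn: imd} from $(u',X_1')$ back to $u$ to obtain $X'$, and use Proposition \ref{prop: adiabatic} again.
\end{proof}

Every $\ga\in\Ga$ is reached from a fundamental weight by steps of the form
\begin{equation}\label{eqn: step}
\ga=s_i\ga',\qquad \ga'(\al_i^\vee)>0 .
\end{equation}
For such a step $E_\ga=\sum_{m\ge0}e_{-i}^mE_{\ga'}$, where $e_{-i}$ is a root vector for $-\al_i$, and this space is stable under $L$. So $f_\ga$ is right $K_L$-invariant. The following lemma describes $f_{\ga'}$ along a $K_L$-orbit.

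\begin{lem}\label{lem: demazure}
Let $g\in G$ and let $e^\ell\ge1$ be the ratio of the two singular values of $g\vert_{E_{s_i\om_i}}$. There are a bounded number of constants $c_0,c_1,\ldots\in[-\infty,\infty)$, with $\max c_m=f_\ga(g)+O(1)$, and for each $\eta\in[0,\ell]$ a circle of elements $k_\theta\in K_L$, such that
\begin{align*}
f_{\om_i}(gk_\theta)&=f_{s_i\om_i}(g)-\eta+O(1),\\
\max_\theta f_{\ga'}(gk_\theta)&=\max_m\,(c_m-m\eta)+O(1).
\end{align*}
The implied constants depend only on $G$.
\end{lem}
\begin{proof}
After multiplying $g$ on the right by an element of $K_L$ we may assume that $gv_{\om_i}$ and $gv_{s_i\om_i}$ are orthogonal, and that the first is the shorter. Put $c_m=\log\Vert ge_{-i}^m\vert_{E_{\ga'}}\Vert$. For $\zeta=e^{-\eta+\ii\theta}$ write $\exp(\zeta e_{-i})=k_\theta h$, with $k_\theta\in K_L$ and $h\in K^*$. Since $\vert\zeta\vert\le1$, the element $h$ stays in a compact subset of $B$. So we may replace $k_\theta$ by $\exp(\zeta e_{-i})$ at the cost of $O(1)$. The first formula is now clear. The second is Cauchy's inequality for the polynomial $\zeta\mapsto g\exp(\zeta e_{-i})\vert_{E_{\ga'}}$.
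\end{proof}

{\bf Existence of the limit.}
Say that $f_\ga$ {\em converges at} $q$, to $M_\ga(q)$, if $f_\ga(b_s(X))/s\to M_\ga(q)$ as $s\to\infty$ and $\Pi(X)\to q$ jointly.

\begin{prop}\label{prop: converge}
Each $f_\ga$ converges at almost every $q\in\cB_u$. Moreover, given a step \eqref{eqn: step}, for almost every $q$ there is an integer $m$ such that
\begin{equation}\label{eqn: recursion}
M_\ga(q)=M_{\ga'}(e_i^tq)+m\,\ep_i(e_i^tq)
\end{equation}
for almost every $t<\ep_i(q)$ sufficiently near $\ep_i(q)$.
\end{prop}
\begin{proof}
Clearly $M_{\om_j}=\om_j(\mu)$. Suppose that $f_{\ga'}$ converges almost everywhere. By $(*)$, for almost every $q$, it converges at $e_i^tq$ for all $t$ in a subset $I$ of full measure of $(0,\ep_i(q))$.

Take any sequences $s_n\to\infty$ and $X_n$ with $q_n=\Pi(X_n)\to q$. Apply Lemma \ref{lem: demazure} to $g=b_{s_n}(X_n)$, and pass to a subsequence along which each $c_m/s_n$ has a limit $\bar c_m\in[-\infty,\infty)$. The determinant of $b_s(X)$ on $E_{s_i\om_i}$ is $\exp\bigl(s(2\om_i-\al_i)(\mu)\bigr)$. So part 1) of Proposition \ref{prop: move} gives $\ell=s_n(\ep_i+\varphi_i)(q_n)+O(1)$, and for $t\in I$ we may take $\eta=s_n(\ep_i(q_n)-t)$. Then all the $k_\theta$ satisfy the hypothesis of part 2) of that proposition. Convergence of $f_{\ga'}$ at $e_i^tq$ therefore gives
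$$M_{\ga'}(e_i^tq)=\max_m\bigl(\bar c_m-m(\ep_i(q)-t)\bigr),\qquad t\in I.$$
The left-hand side does not depend on the sequences. Hence neither does its limit $\max\bar c_m$ as $t\to\ep_i(q)$. But $\max\bar c_m$ is the limit of $f_\ga(g)/s_n$. So $f_\ga$ converges at $q$, and \eqref{eqn: recursion} holds with $m$ the least index for which $\bar c_m$ is maximal.
\end{proof}

Put $M_\bi=(M_\kappa)_{\kappa\in\Ga_\bi}$. We now pass from the norms $f_\ga$ to the minors.

\begin{prop}\label{prop: minors}
$1)$ The image of Lebesgue measure on $\lp$ under $M_\bi\circ\Pi$ is a positive constant times the measure $\prod_{\al>0}\al(\lambda(y))\,dy$ on $\cC_\bi$.

$2)$ Let $y\in\cC_\bi$ be generic, and for $b\in B$ write $f_\bi(b)=(f_\kappa(b))_{\kappa\in\Ga_\bi}$. If $s$ is large and $f_\bi(b)/s$ is near $y$ then, for all $\ga\in\Ga$,
$$\log\vert\Delta_\ga(b)\vert=f_\ga(b)+O(1)=\Delta_\ga^\trop(f_\bi(b))+O(1).$$
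\end{prop}
\begin{proof}
Let $U_1\subset U$ be the exponential of the closed unit ball. For $n,n'\in U_1$ we have $f_\ga(nbn')=f_\ga(b)+O(1)$. The vectors $n'v_\ga$ span $E_\ga$, and the adjoints of the $n$ applied to $v_{\om_j}$ span $E_j$. Hence
$$\max_{n,n'\in U_1}\log\vert\Delta_\ga(nbn')\vert=f_\ga(b)+O(1).$$
Now $\Delta_\ga(nbn')$ is a polynomial of bounded degree in $(n,n')$. So the set of $(n,n')\in U_1^2$ at which $\log\vert\Delta_\ga\vert<f_\ga-A$ has measure tending to zero as $A\to\infty$, uniformly in $b$.

The maps $b\mapsto nbn'$ preserve $\mu$ and $dn$, and move $\lambda$ by $O(1)$. So they change the left-hand side of \eqref{eqn: density} by a bounded factor. Averaging over $U_1^2$, we deduce that on any ball in $\lp$ the set of $X$ at which $\log\vert\Delta_\ga(b_s(X))\vert<f_\ga(b_s(X))-A$ has measure tending to zero as $A\to\infty$, uniformly in $s\ge1$. Therefore
\begin{equation}\label{eqn: in measure}
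y(b_s(X))/s\to M_\bi(\Pi(X))\quad\text{in measure on every ball.}
\end{equation}

On the other hand the density of the distribution of $(y(b_s(X))/s,\theta)$ is $s^{-N}$ times the density on the right of \eqref{eqn: density}, evaluated at $(sy,\theta)$. This is locally bounded, uniformly in $s\ge1$. At generic $y\notin\cC_\bi$ it tends to zero, by \eqref{eqn: dominant}. Suppose $y\in\cC_\bi$ is generic. In an orthonormal weight basis of $E_j$ no matrix entry other than $\Delta_{w_0\om_j}$ contains that monomial, since the others have different weights under $T\times T$. So they are exponentially smaller, the last product in \eqref{eqn: density} tends to $1$, and the density tends to $\prod\al(\lambda(y))$. Since $X$ is bounded whenever $y(b_s(X))/s$ is, part 1) follows by dominated convergence.

For 2), let $\phi$ be a nonzero left or right derivative of some $\Delta_\kappa$, $\kappa\in\Ga_\bi$, along $\operatorname{Lie}(U)$. Then $\log\vert\phi\vert\le f_\kappa+O(1)$. By \eqref{eqn: dominant}, \eqref{eqn: in measure} and part 1), $\phi^\trop(y)\le y_\kappa$ almost everywhere on $\cC_\bi$, and hence everywhere on it. Thus $\phi/\Delta_\kappa$ is bounded on the region $y(b)\in\cC_\bi$.

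By the first paragraph there is a $b'=nbn'\in U_1bU_1$ with $\log\vert\Delta_\ga(b')\vert=f_\ga(b)+O(1)$ for all $\ga\in\Ga$. Applying \eqref{eqn: dominant} to $b'$ gives the second equality in 2). A generic point of $\cC_\bi$ is an interior point, so the distance from $y(b')$ to the boundary of $\cC_\bi$ tends to infinity with $s$. Now pass from $b'$ to $b$ along the one-parameter subgroups through $n$ and $n'$. The speed of $y$ is bounded as long as it remains in $\cC_\bi$. So it does remain there, and $y(b)=y(b')+O(1)$. Applying \eqref{eqn: dominant} to $b$ finishes the proof.
\end{proof}

Call a real period {\em elementary} if it is an integral linear combination of continuations, along paths in $\cB$, of the functions $\om_j(\mu)$ and \eqref{eqn: eps}. The main result of this section is:

\begin{thm}\label{thm: wkb}
There is an open set $\cB^\circ\subset\cB_u$ of full measure on which each $M_\ga$ is locally an elementary real period, $M_\ga=\Delta_\ga^\trop(M_\bi)$, and
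$$\log\vert\Delta_\ga(b_s(X))\vert=f_\ga(b_s(X))+O(1)=sM_\ga(\Pi(X))+O(1),$$
locally uniformly in $X\in\Pi^{-1}(\cB^\circ)$.
\end{thm}
\begin{proof}
Call $q$ {\em good} if all the $f_\ga$ converge at $q$ and $M_\bi(q)$ is a generic point of $\cC_\bi$. Almost every point is good, by Propositions \ref{prop: converge} and \ref{prop: minors}. Part 2) of Proposition \ref{prop: minors} applies to $b_s(X)$ whenever $s$ is large and $\Pi(X)$ is near a good point $q$. It has the following consequence:
\begin{enumerate}
\item[$(**)$] Any integral linear relation among the numbers $M_\ga(q)$ holds among the $f_\ga(b_s(X))$, up to $O(1)$, for $s$ large and $\Pi(X)$ near $q$.
\end{enumerate}
Indeed the $\Delta_\ga^\trop$ are integral linear forms near $M_\bi(q)$, and such a form is zero if it vanishes at a generic point.

It suffices to show that, on an open set of full measure, $M_\ga$ is locally an elementary real period and $f_\ga(b_s(X))=sM_\ga+O(1)$ locally uniformly. This is clear for the $\om_j$. Assume it holds for $\ga'$ on such a set $S$, and consider a step \eqref{eqn: step}. For almost every $q_0$ we can choose $t_0$ so that $q_0'=e_i^{t_0}q_0$ is a good point of $S$ and \eqref{eqn: recursion} holds. By Proposition \ref{prop: move} and the $K_L$-invariance of $f_\ga$, we have $M_\ga(q_0')=M_\ga(q_0)$ and $\ep_i=M_{s_i\om_i}-M_{\om_i}$. So \eqref{eqn: recursion} is an integral linear relation at $q_0'$. By $(**)$,
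$$f_\ga(b_s(X'))=sH(\Pi(X'))+O(1),\qquad H:=M_{\ga'}+m\ep_i,$$
for $\Pi(X')$ near $q_0'$. Part 2) of Proposition \ref{prop: move}, with $k$ taken from Lemma \ref{lem: demazure}, now yields
$$f_\ga(b_s(X))=sH(e_i^tq)+O(1),\qquad q=\Pi(X),$$
uniformly for $(q,t)$ near $(q_0,t_0)$. In particular $M_\ga(q)=H(e_i^tq)$, and this is independent of $t$.

The germ $H$ is an elementary real period at $q_0'$. Continue it along the lift to the wall, then along the string from $W_i(q_0')$ to $W_i(q_0)$, and then back along the lift to $q_0$. It is constant on the leaves. By analyticity it also remains constant along the strings. So the resulting germ at $q_0$ is $q\mapsto H(e_i^{t_0}q)=M_\ga(q)$.
\end{proof}

\begin{rmk}
By \eqref{eqn: dominant}, any regular function $\phi\ne0$ on $B$ satisfies
$$\log\vert\phi(b_s(X))\vert=s\phi^\trop(M_\bi)+O(1)$$
locally uniformly on an open set of full measure. This applies to the entries of the Stokes multiplier in any representation. The identities $M_\ga=\Delta_\ga^\trop(M_\bi)$ are the tropical Pl\"ucker relations of \cite{BZ97}, which also govern Mirkovi\'c--Vilonen polytopes \cite{Kam}.
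\end{rmk}

\section{Action Variables}\label{sn: actions}

We normalise the Poisson structure on $\lp$ so that a function $H$ has Hamiltonian flow $\dot X=\ii[\nabla H,X]$.

\begin{lem}\label{lem: periodic}
If $H$ is an elementary real period and $u\in\la_+$ then the flow of $H\circ\Pi_u$ has period $2\pi$.
\end{lem}
\begin{proof}
These flows commute and preserve the compact fibres of $\Pi_u$. Above the part of $\cB$ lying over $\la_+$ the fibres form a locally trivial fibration, by Lemma \ref{lem: base}, and the time $2\pi$ map is analytic in $(u,X)$. So the assertion is stable under continuation and under integral linear combinations. It is clear for $\om_j(\mu)$.

It remains to treat $H=\om_i(Z_c)$ from \eqref{eqn: eps}, for $u$ near the wall, where $c$ lies over a circle $\vert x\vert=R$. We use the standard factorisation argument for Lax equations. Put $\cL(x)=X-xu=\Ad_g(w)$ and $\Theta(x)=\Ad_g(\om_i)$. Then $\Theta$ is holomorphic near the circle and commutes with $\cL$. Split its Laurent series as $\Theta_++\Theta_-$, where $\Theta_-$ contains the negative powers. The gradient of $H$ is the constant term of $\Theta$, so the flow is
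$$\dot\cL=\ii[\Theta_+,\cL]=-\ii[\Theta_-,\cL].$$
Solve $\dot g_\pm=\pm\ii\Theta_\pm g_\pm$ with $g_\pm(0)=1$ in the adjoint group. Each of $g_\pm(t)$ conjugates the initial $\cL$ and $\Theta$ to their values at time $t$. Differentiating, we find that $g_-^{-1}g_+=\exp(\ii t\,\Theta\vert_{t=0})$, which is $1$ at $t=2\pi$. At that time $g_+$ and $g_-$ glue to a holomorphic map on the Riemann sphere equal to $1$ at $\infty$. So $g_\pm=1$, and $X$ has returned to its initial value.
\end{proof}

By part 1) of Proposition \ref{prop: minors}, the analytic map $M_\bi$ is a local diffeomorphism on an open subset of full measure of $\cB^\circ$. Replace $\cB^\circ$ by this subset, and do the same for each of the finitely many words $\bi$. Put $\Omega:=\Pi^{-1}(\cB^\circ)$.

\begin{thm}\label{thm: actions}
The map $M_\bi$ is a diffeomorphism from $\cB^\circ$ onto an open subset of full measure of $\cC_\bi$. Its $r$ components $M_{w_0\om_j}=\om_j(\lambda)$ are Casimirs. The other $N$ generate an action of a compact torus on $\Omega$, whose orbits are the fibres of $\Pi$.
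\end{thm}
\begin{proof}
The statement about the image follows from Proposition \ref{prop: minors}. For injectivity, suppose $M_\bi(q)=M_\bi(q')=y$. Let $\mathbb D\subset\cB^\circ$ be a closed ball about $q$ on which $M_\bi$ is injective. The set
$$\mathcal T_s=\{b\in K^*\ \vert\ \vert y(b)-sy\vert\le A\}$$
is connected, since by Lemma \ref{lem: density} it is the product of a ball and a torus. As $b_s$ is a diffeomorphism, $b_s^{-1}(\mathcal T_s)$ is connected too. By Theorem \ref{thm: wkb}, for suitable $A$ and all large $s$, this set contains the fibres over $q$ and $q'$ and does not meet $\Pi^{-1}(\partial\mathbb D)$. So it lies in $\Pi^{-1}(\mathbb D)$. Hence $q'\in\mathbb D$ and $q'=q$.

Since $\Pi^{-1}(\mathbb D)\cong\mathbb D\times\Pi^{-1}(q)$, the same argument shows that $\Pi^{-1}(q)$ is connected. It has dimension $N$. The $N$ Hamiltonian vector fields are tangent to it and independent, because $M_\bi\circ\Pi$ is a submersion. By Lemma \ref{lem: periodic} they generate a torus action, which is therefore transitive on the fibre.
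\end{proof}

Theorems \ref{thm: wkb} and \ref{thm: actions} together give the theorem of the introduction. In particular, on almost every coadjoint orbit the action variables of the Mishchenko--Fomenko system fill the string polytope, up to a closed null set.

\appendix
\section{Remaining Proofs}\label{apx: pfs}

\begin{proof}[Proof of Lemma \ref{lem: base}]
Write $\ld_{u,q}=a_0x^{2N}+a_1x^{2N-1}+\cdots$ and $\varpi=\prod_{\al>0}\al$. Then $a_0=\varpi(u)^2$ and $a_1=-2\varpi(u)\,d\varpi_u(\mu)$. Modulo the ideal $(a_0^2,a_0a_1,a_1^3)$ one has the classical congruence
$$\Disc_{2N}\equiv(a_1^2-4a_0a_2)\,a_2^2\,\Disc_{2N-2}(a_2,a_3,\ldots).$$
Hence $D$ is a polynomial. Let $u$ be on the $i$th wall and $q=\Pi_u(X)$. By \eqref{eqn: sheet}, $a_2=\sigma\al_i(\lambda_L)^2$, where $\sigma=\prod\al(u)^2$ over the positive roots other than $\al_i$. The congruence becomes
$$D=-16\,\sigma\,\ep_i\varphi_i\,a_2^2\,\Disc_{2N-2}(\ld_{u,q}).$$
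The polynomials $P_j(X-xu)$ are $K_L$-invariant, and $\delta$ maps the $K_L$-orbit of $X$ onto the segment from $s_i\lambda_L$ to $\lambda_L$. This gives 3), and shows that the zeros are simple on all of $\cB$. They are non-real because $\ld\ge0$ on $\lp$.

At a simple zero, $X-xu$ is a smooth point of the reduced hypersurface $\ld=0$. So the centraliser of its semisimple part has semisimple rank one. Its nilpotent part is nonzero, because $\ld\vert_\lt$ is a square. Thus $X-xu$ is regular for every $x\in\IC$. For regular $u$ this implies that the Mishchenko--Fomenko Hamiltonians have independent differentials at $X$, by Bolsinov's criterion \cite{Bol}. So $\cB$ is open over $\la_+$. By properness it is also closed in the set $\{D\neq0\}$. Now take a small half-ball in $\la'_+\times Q$ about a point of $\cB$ over a wall. Its part over $\la_+$ is connected and meets $\cB$, so lies in $\cB$. Hence so does the whole half-ball. This proves 1).

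A general affine line with a given direction meets a reduced hypersurface transversally. So the polynomial $D(u,\Pi_u(X))$ is not identically zero, for any $u\in\la_+'$. The image of the polynomial map $\Pi_u$ thus has interior points, so $\Pi_u$ is a submersion almost everywhere. Together with Sard's theorem this gives 2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: foliation}]
Fix $(u,q)\in\cB$, and let $\dot q\in Q$ be a variation annihilating $\mu$ and every $\Real Z_c$. For a weight $\om$ consider the form $\xi=\om(\dot w)\,dx/x$ on the smooth compactification of $\Sigma$. Near a point of $\lt$ where a single positive root $\al$ vanishes, $\al^2$ and the linear functions orthogonal to $\al$ are coordinates on $\lt/W$. At a ramification point $\al(w)^2$ is an analytic function of $(x,q)$ with a simple zero in $x$, so $\xi$ is holomorphic there. The sheets \eqref{eqn: sheet} depend analytically on $q$; over a wall this is seen by applying the same coordinates to $w/x$. So $\xi$ has at most simple poles, lying over $0$ and $\infty$.

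The residues of $\xi$ are real, because $\lambda$ and $\lambda_L$ are real on the open set $\cB_u$. By hypothesis all the periods of $\xi$ are real. So the residues vanish, and then $\xi=0$, being holomorphic with real periods. Thus $\dot w=0$ and $\dot q=0$. This gives the local coordinates.

Let $u\in\la_+$ and $v\in\la$. The flow of $V_v$ on the compact fibre over $q$ has an invariant probability measure. Let $\bar q$ be the average of $\partial_v\Pi_u$ for this measure. Averaging Lemma \ref{lem: identity} shows that the tangent vector $(v,\bar q)$ annihilates every real period. So the differentials of the real periods span a space of dimension exactly $r+N$, and each real period is locally a function of the $r+N$ chosen ones.

In a chart about a point over a wall, the last statement extends every real period analytically to the wall. Over $\la_+$ the branch points stay distinct, finite and nonzero, so loops can be deformed along any path. This gives the continuation.
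\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: transport}]
Write $D(u,X)$ for $D(u,\Pi_u(X))$. We claim that its zero set has codimension at least two in $\la_+\times\lp$. If $\ld(X-xu)$ has a real zero then $X$ is in the sum of $\IR u$ and the set of non-regular elements of $\lp$, and the latter set has codimension three. Otherwise there are two complex conjugate multiple zeros. So the projective line spanned by $u$ and $X$ meets the reduced hypersurface $\ld=0$ non-transversally at two distinct points.

A reduced plane curve has only finitely many such lines. On the other hand a divisor in the Grassmannian of lines is ample, and so contains infinitely many lines of a general plane. The pairs $(u,X)$ in question therefore lie in a complex subvariety of $\g\times\g$ of codimension at least two. They form a $K$-invariant subset of $\lp\times\lp$ of real codimension at least two, and the claim follows.

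Now fix $u$. For almost every $X$ the zeros of $D(\cdot,X)$ in $\la_+$ form a set of dimension at most $r-2$ which does not contain $u$. Almost every segment from $u$ to the $i$th wall misses this set. By Fubini's theorem and Lemma \ref{lem: base} we can choose the segment $u(\tau)$ so that
$$m(X):=\min_{0\le\tau\le1}\vert D(u(\tau),X)\vert$$
is positive almost everywhere. The function $m$ is continuous and semi-algebraic. By the \L ojasiewicz inequality, on a ball $\mathbb B$ about $0\in\lp$ it is bounded below by a power of the modulus of a nonzero polynomial. So $\log m$ is integrable. A real polynomial in $\tau$ of bounded degree has a bounded number of intervals of monotonicity, and hence
$$I:=\int_{\mathbb B}\int_0^1\bigl\vert\partial_\tau\log\vert D(u(\tau),X)\vert\bigr\vert\,d\tau\,dX<\infty .$$

The flow \eqref{eqn: imd} preserves $\mathbb B$ and Lebesgue measure, and $V_v(D)=0$. So the total variation of $\log\vert D\vert$ along a solution, integrated over its initial values at any time $\tau_0<1$, equals $I$ for every $s$. Let $0<\eta<1$. It follows that the initial values with $m(X)\ge\sqrt\eta$ whose solution reaches $\vert D\vert<\eta$ form a set of measure at most $2I/\vert\log\eta\vert$.

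Suppose the lift starting at $(u,\Pi_u(X))\in\cB$ cannot be completed. It stays bounded, since $\lambda$ is constant on the leaves. So it passes through a point where $\vert D\vert<\eta$. By Proposition \ref{prop: adiabatic}, so does the solution through $X$ for all large $s$. By Fatou's lemma the set of such $X\in\mathbb B$ with $m(X)\ge\sqrt\eta$ has measure at most $2I/\vert\log\eta\vert$. Letting $\eta\to0$ shows that almost every lift can be completed. For lifts starting on the wall, argue in the same way with $\tau_0=1-1/s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: coalesce}]
Work in a faithful unitary representation of $K$. Let $F$ be the solution of \eqref{eqn: ode} of the form $(1+O(x))x^{-\ii X/\pi}$ at $0$. It is $K$-valued for $x>0$ and continuous in $(u,X)\in\la\times\lp$. For regular $u$ write $F_+=FC$, with $C=C(u,X)\in K$. Continuing to the negative real axis gives
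$$Kb(u,X)=Ke^XC(u,X).$$
Let $F_L$ be the solution defined in the same way from $(u,X_L)$. It is $K_L$-valued, and $C(u,X_L)\in K_L$. For $u$ near $u_0$ the element $\Psi=\ad_u^{-1}(X-X_L)/\pi$ is bounded, and a direct calculation gives
$$\frac{d}{dx}\bigl(F^{-1}(1+\Psi/x)F_L\bigr)=O(x^{-2}),\qquad x\ge1,$$
uniformly for $\vert X\vert\le R$. So $\Phi(u,X):=\lim_{x\to+\infty}F^{-1}F_L$ exists and is continuous, even at $u_0$. Comparing asymptotics at $+\infty$ gives
$$C(u,X)=\Phi(u,X)\,C(u,X_L).$$
Moreover $\Phi(u_0,\Ad_kX)=k\Phi(u_0,X)k^{-1}$ for $k\in K_L$. Hence, as $u\to u_0$, the distance from $Kb(u,\Ad_kX)$ to
$$Ke^X\Phi(u_0,X)\,\psi(k),\qquad\psi(k):=k^{-1}C(u,\Ad_kX_L),$$
tends to zero uniformly in $k$ and $X$. Scaling $X_L$ to zero gives a homotopy from $\psi:K_L\to K_L$ to the inversion map. So $\psi$ has degree $\pm1$ and is surjective. Both sets in the statement are therefore within Hausdorff distance $o(1)$ of $Ke^X\Phi(u_0,X)K_L$.
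\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: density}]
Let $\be_k=-w_k\al_{i_k}$, and write $b=t\,x_{\be_1}(z_1)\cdots x_{\be_N}(z_N)$ in terms of root subgroups. The weight $\ga_k^-:=\ga_k+\be_k$ is the element of $\Ga_\bi\cap W\om_{i_k}$ preceding $\ga_k$. The factors after the $k$th fix $v_{\ga_k}$. The $k$th factor adds to it a nonzero constant multiple of $z_kv_{\ga_k^-}$, and this vector is fixed by the $k$th and all later factors. Hence
$$\Delta_{\ga_k}=\text{const}\cdot z_k\Delta_{\ga_k^-}+(\text{a regular function of }t,z_1,\ldots,z_{k-1}).$$
This triangular system proves the first statement (cf. \cite{FZ}). Its Jacobian gives
$$e^{2\rho(\mu)}d\mu\,dn=\text{const}\cdot\prod_j\vert\Delta_{w_0\om_j}\vert^2\,dy\,d\theta .$$
Since $\prod_j\Vert b\vert_{E_j}\Vert^2=e^{2\rho(\lambda)}$, the two sides of \eqref{eqn: density} agree.

By Theorem \ref{thm: boalch} the normalised Liouville measure of each orbit in $\lp$ is sent to that of the dressing orbit $Ke^\lambda K\subset K\backslash G$. The latter is a constant times $e^{-2\rho(\mu)}$ times the $K$-invariant measure \cite{AMW}. The $G$-invariant measure on $K\backslash G$ is $e^{4\rho(\mu)}d\mu\,dn$. So the image of Lebesgue measure is $h(\lambda)e^{2\rho(\mu)}d\mu\,dn$ for some function $h$.

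To find $h$, compare the distributions of $\lambda$. On $\lp$ the radial density is $\prod\al(\lambda)^2$, and on $K\backslash G$ it is $\prod\sinh^2\al(\lambda)$. The mean of $e^{-2\rho(\mu)}$ over the orbit is $\prod\al(\lambda)/\sinh\al(\lambda)$, by Harish-Chandra's formula for complex groups (\cite{Hel}, Chapter IV). Therefore $h$ is a constant times $\prod\al(\lambda)/\sinh\al(\lambda)$.
\end{proof}

\section{The Cone and the Unitary Group}\label{apx: cone}

With the usual signs for the $v_\ga$, a general element of $B$ can be written as $b=n't\bar w_0n$. Here $\bar w_0$ is the standard lift of $w_0$, the elements $n,n'$ lie in the opposite unipotent group, and $t\in T$ satisfies $t^{\om_j}=\Delta_{w_0\om_j}(b)$. Let $\chi_j$ be the simple root coordinates on the opposite unipotent group. The {\em extended string cone} $\cC'$ is defined by the $2r$ inequalities $\chi_j(n)^\trop\le0$ and $\chi_j(n')^\trop\le0$.

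Berenstein and Kazhdan \cite{BK} showed that $\lambda(y)$ is dominant on $\cC'$, and that the integral points with given $\lambda(y)$ form the crystal of an irreducible representation of the Langlands dual group. After a linear change of coordinates the slices are the string polytopes of \cite{BZ01}; see also \cite{ABHL}.

\begin{lem}
$\cC_\bi=\cC'$.
\end{lem}
\begin{proof}
Each of $\chi_j(n)$ and $\chi_j(n')$ is a matrix coefficient of a fundamental representation $E_l$ divided by $\Delta_{w_0\om_l}$. So $\cC_\bi\subset\cC'$.

Conversely let $y\in\cC'$ be generic, and define $b$ by $\Delta_\kappa(b)=e^{sy_\kappa}$. Then $b$ is totally positive, and so are $n$ and $n'$, because the twist map preserves total positivity \cite{BZ97,FZ}. So $n$ is a product of $N$ simple root elements with positive parameters, whose sum is $\sum\chi_j(n)$. This sum is bounded as $s\to\infty$. Hence $n$ is bounded, and similarly so is $n'$. Since $\lambda(y)$ is dominant we obtain $\log\Vert b\vert_{E_j}\Vert=sy_{w_0\om_j}+O(1)$, and so $y\in\cC_\bi$ by \eqref{eqn: dominant}. As $\cC'$ is convex with nonempty interior, its generic points are dense in it.
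\end{proof}

\begin{eg}
Let $K=SU(n)$ and $\bi=(1;2,1;3,2,1;\ldots)$. Then $\Ga_\bi$ consists of the proper intervals $\{k-j+1,\ldots,k\}\subset\{1,\ldots,n\}$, and $\Delta_\ga$ is the minor with rows $1,\ldots,j$ and columns $\ga$. These are the minors studied in \cite{ANXZ}. The number $\exp(2f_\ga)$ is the product of the $j$ largest eigenvalues of the $k\times k$ corner of the monodromy matrix $b^\dagger b$. So on $\Omega$ all these eigenvalues have the form $\exp(2sm^{(k)}_j+O(1))$. The $m_j^{(k)}$ form a Gelfand--Zeitlin pattern, and each is locally the real part of a period of $w\,dx/(2\pi\ii x)$ on the plane curve $\det(X-xu-w)=0$.
\end{eg}

\begin{rmk}
Near the boundary of the chamber some of the loops can be named. Let $u_0$ be in the closed chamber, with centraliser $L$, and let $w_L$ be the longest element of the Weyl group of $L$. Suppose $X_L$ is regular, and let $c$ be a large circle on the sheet \eqref{eqn: sheet} for $u_0$. Then for $u\in\la_+$ near $u_0$,
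$$f_{w_L\om_j}(b(u,sX))=s\,\om_j(Z_c)+O(1).$$
Indeed along the segment from $u$ to $u_0$ the flow \eqref{eqn: imd} moves $\Pi$ by $O(\vert u-u_0\vert)$, uniformly in $s$. So the loop persists, and $Z_c$ changes by $O(1/s)$ by \eqref{eqn: voros}. One concludes with Lemma \ref{lem: coalesce}, as in part 1) of Proposition \ref{prop: move}. For $SU(n)$ this says that, as $u_1,\ldots,u_k$ coalesce, the $m^{(k)}_j$ are the periods which degenerate to the eigenvalues of the $k\times k$ corner of $X$.
\end{rmk}

\end{document}
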